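\documentclass[10pt]{article}
\usepackage{amsfonts,a4wide,amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Nm}{N}

\title{Effective bounds for integral points\\ with more places than divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In dimension at least two, the methods of Runge and Baker bound the $S$-integral points on the complement of $n$ divisors in general position only when $|S|<n$. We go beyond this limit, unconditionally and in every dimension, for $n$ hyperplane sections with $n$ large. The set $S$ may have $An$ elements for any fixed $A$ if its primes have norm at most $\exp(n^{c})$, and $n(\log n)^{1/2-o(1)}$ elements if their norms are polynomial in $n$. Our height bound is polynomial in $n$, does not depend on $S$, and holds for all points of bounded degree at once. It follows from an effective improvement of Liouville's inequality for approximation to hypersurfaces.
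\end{abstract}

\section{Introduction}

To list the integral points of an affine variety, one needs a bound for their height. For many curves, Baker's method provides one for every finite set $S$ of places \cite{Bilu}. In higher dimension it has a basic limitation: linear forms in logarithms control the distance to a point, whereas an integral point of large height need only come close to a hypersurface at infinity.

The known general results avoid this difficulty by counting. Suppose that there are $n$ ample divisors at infinity and that no $m+1$ of them meet. Runge's method, in Levin's version \cite{Levin08}, applies if $m|S|<n$. If any $m$ of the divisors meet in a finite set and suitable units exist, Baker's method applies if $(m-1)|S|<n$ \cite{Levin14}. Le Fourn \cite{LF19,LF} relaxes both conditions for points that stay away from a given closed subset, and Mello \cite{Mello} proves an analogue on abelian varieties. Bajpai and Bennett \cite{BB} treat unit equations with five terms and three places. Habegger's bounded height theorem \cite{Hab} needs multiplicative relations between units, which are guaranteed only if $|S|<n$. All these results require fewer places than divisors, counting only the places where the point may approach the boundary. With $n$ places, each divisor can have a place of its own, at which the point approaches that divisor and nothing else.

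The aim of this article is to obtain effective bounds in that situation. We first fix some notation.

For a place $v$ of a number field $L$, the absolute value $|\cdot|_v$ extends a standard one on $\Q$, and $n_v=[L_v:\Q_v]/[L:\Q]$. For a nonzero vector $x$ we put $\|x\|_v=\max_j|x_j|_v$ and $h(x)=\sum_v n_v\log\|x\|_v$. A linear form is identified with its vector of coefficients.

Let $K$ be a number field and $X\subset\PP^N_K$ a closed subvariety. Let $D_1,\dots,D_n$ be the divisors cut out on $X$ by linear forms $\ell_1,\dots,\ell_n$ over $K$, and $D$ their union. We assume that \emph{no $m+1$ of the $D_i$ have a common point}. For $P\in(X\setminus D)(L)$ with coordinates $x$, the local heights are
\[
\lambda_{i,v}(P)=\log\frac{\|\ell_i\|_v\|x\|_v}{|\ell_i(x)|_v},\qquad \lambda_{i,v}^+=\max(\lambda_{i,v},0).
\]
We measure the configuration by a real number $\eta\geq1$ such that
\begin{equation}\label{eqeta}
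h(\ell_i)\leq\eta\quad\text{for all } i,\qquad \sum_v n_v\min_{i\in I}\lambda^+_{i,v}(P)\leq\eta\quad\text{whenever } |I|=m+1,
\end{equation}
for all $L\supset K$ and all such $P$. The effective Nullstellensatz \cite{MW} provides such an $\eta$. For hyperplanes in general position in $X=\PP^N$ we have $m=N$, and Cramer's rule allows
\begin{equation}\label{eqetaPN}
\eta=(N+1)\bigl(\max_i h(\ell_i)+\log(N+1)\bigr).
\end{equation}
Finally, $S$ is a finite set of places of $K$ containing the archimedean ones, and
\[
N_S(P)=\sum_{i=1}^n\ \sum_{v\text{ not above }S}n_v\lambda_{i,v}(P)\geq0 .
\]
The point $P$ is \emph{$S$-integral} if $N_S(P)=0$.

\begin{thm}\label{thmmain}
For every integer $\delta\geq1$ there is an effectively computable $c=c(K,N,m,\delta)>0$ with the following property. Put $\tau=1+|S|/n$, and let $P^*\geq3$ be such that at most $n/(8m\delta)$ finite places of $S$ have norm greater than $P^*$. Assume that
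\begin{equation}\label{eqcond}
\tau^2\log(2\tau\log P^*)\leq c\log n .
\end{equation}
Then for every extension $L/K$ of degree at most $\delta$ and every $P\in(X\setminus D)(L)$,
\begin{equation}\label{eqmain}
N_S(P)\geq\sqrt n\,h(P)-n^2\eta .
\end{equation}
\end{thm}

\begin{cor}\label{corint}
Let $A\geq1$. There are effectively computable $c'>0$ and $n_0$, depending only on $K,N,m,\delta$ and $A$, with the following property. Let $n\geq n_0$, and assume one of the two conditions below.
\begin{itemize}
\item[$(a)$] $|S|\leq An$, and the finite places of $S$ have norm at most $\exp(n^{c'})$.
\item[$(b)$] $|S|\leq c'n\sqrt{\log n/\log\log n}$, and the finite places of $S$ have norm at most $\exp((\log n)^A)$.
\end{itemize}
Then every $S$-integral point of $X\setminus D$ of degree at most $\delta$ over $K$ satisfies $h(P)\leq n^{3/2}\eta$.
\end{cor}

\begin{rem}
We comment on the scope of these statements.
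\begin{itemize}
\item There is no exceptional set and no hypothesis on units. By a Veronese embedding, the results also cover sections by hypersurfaces of bounded degree.

\item By the product formula, \eqref{eqmain} gives
\[
\sum_{i=1}^n\ \sum_{v\text{ above }S}n_v\lambda_{i,v}(P)\leq(n-\sqrt n)\,h(P)+2n^2\eta .
\]
Liouville's inequality has the coefficient $n$. The Subspace Theorem gives a much smaller coefficient, but it is ineffective.

\item The field $L$ enters only through its degree. Even for the projective line, this should be compared with \cite[Corollary 1.2]{LF}, where $S$ has fewer than $n$ finite places and the bound involves the class number and the $S$-regulator of $L$.

\item A bound independent of $S$ requires some restriction on the size of the primes. Indeed, take $\ell_i=x_0+ix_1$ on $\PP^1_\Q$. The $n$-term progressions of primes \cite{GT} give infinitely many points, each integral for a set of $n+1$ places.

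\item We do not reach an effective bound for every $S$, and \eqref{eqcond} forces $n$ to be large. For small $n$, the theorems quoted above are therefore not superseded. According to \cite[\S1]{Mello}, a recent preprint of OpenAI claims an effective form of Vojta's conjecture, and Alp\"oge has made a related announcement. That claim would yield effective bounds for every $S$. Nothing here depends on it. Apart from it, we know of no effective result in dimension at least two that allows $|S|\geq n$ under a general position hypothesis alone.
\end{itemize}
\end{rem}

As an illustration, we obtain a theorem of Sylvester type in which the polynomial is the unknown.

\begin{thm}\label{thmpoly}
For every $d\geq1$ there are effectively computable $c''>0$ and $n_0$ with the following property. Let $n\geq n_0$, and let $f\in\Z[T]$ have degree at most $d$ and coprime coefficients, one of which exceeds $\exp(n^2)$ in absolute value. If $f(1)f(2)\cdots f(n)\neq0$, this product has a prime factor greater than
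\[
c''\,n\,(\log n)^{3/2}(\log\log n)^{-1/2}.
\]
\end{thm}

A condition $|S|<n$ could at best give a prime factor of size about $n\log n$.

The proof uses no lower bound for linear forms in logarithms. By the box principle, many of the numbers $\ell_i(x)$ are, up to small factors, values of a single monomial $X^b$ at points of small height. They also depend linearly on the few coordinates of $x$. Hence, at every scale below $h(x)$, they have much better simultaneous approximations than so many numbers should have. We insert approximations at many scales into one interpolation determinant. In Roth's method the approximations are hypothetical, which makes it ineffective. Here Dirichlet's principle constructs them from a single point.

Several ideas are borrowed. Interpolation determinants are due to Laurent \cite{Laurent}. Their combination with Roth's use of many approximations at separated scales is, as we recall it, the mechanism of \cite{Pi}. Approximations produced by the box principle also drive the work of Zhang \cite{Zhang} and Pasten \cite{Pasten} on the $abc$ conjecture. Selecting similar terms among many goes back to Ramachandra and Shorey \cite{RS}, and moving rounding errors into the coefficients is as in \cite{Bombieri}. The zero estimate adapts the arguments of Philippon \cite{Philippon} and of Faltings' product theorem \cite{Faltings}. No result of the papers cited in this paragraph is used.

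Section 2 collects standard tools. Theorem \ref{thmmain} is proved in section 3, and Corollary \ref{corint} and Theorem \ref{thmpoly} in section 4.

\section{Reminders on heights and multiplicities}

All constants below are effectively computable. We write $h^+(x)=h((1,x))$ for the affine height of a vector or a linear form, and $h(z)=h((1,z))$ for a number $z$.

We fix a place $w$ of $K$ above $2$, with prime ideal $\gp$, and put
\[
\varpi=\frac{\log\Nm\gp}{[K:\Q]},\qquad \nu(z)=-n_w\log|z|_w=\varpi\ord_\gp z .
\]
The product formula reads $\nu(z)=\sum_{v\neq w}n_v\log|z|_v$ for $z\in K^*$.

\subsection{Units and Dirichlet's principle}

\begin{lem}\label{lemunits}
Let $\mathcal E$ be a subgroup of finite index of $\Ocal_K^*$. There is $C=C(K,\mathcal E)$ such that:

$(a)$ every $z\in K^*$ lies in $t\mathcal E$ for some $t$ with $h(t)\leq C+\sum_{v\nmid\infty}n_v\bigl|\log|z|_v\bigr|$;

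$(b)$ every point of $\PP^N(K)$ has coordinates $x$ with $\sum_{v\nmid\infty}n_v\bigl|\log\|x\|_v\bigr|\leq C$ and $h^+(x)\leq h(x)+C$.
\end{lem}

\begin{proof}
By the unit theorem, a number or a vector can be multiplied by an element of $\mathcal E$ so that the logarithms of its archimedean norms differ by $O(1)$. With the product formula this gives $(a)$. For $(b)$, first scale $x$ so that its coordinates generate one of a fixed set of representatives of the ideal classes.
\end{proof}

\begin{lem}\label{lemDir}
There is $c_0=c_0(K)\geq0$ with the following property. Let $x\in K^M$ be nonzero and let $e\geq1$ be an integer. Then there are a nonzero $y\in\Ocal_K^M$ and $u\in K$ such that
\[
\nu(y_j-ux_j)\geq\varpi e\ \text{ for all } j,\qquad \nu(u)\geq-\min_j\nu(x_j),
\]
and $\log\|y\|_v\leq(1-1/M)\varpi e+c_0$ for every archimedean $v$.
\end{lem}

\begin{proof}
Say $\nu(x_1)$ is minimal. The map $y\mapsto(y_j-y_1x_j/x_1)_{j\geq2}$ is a homomorphism from $\Ocal_K^M$ to $(\Ocal_K/\gp^e)^{M-1}$. Consider the $y$ whose coordinates in a fixed integral basis lie between $0$ and $\exp((1-1/M)\varpi e)$. There are more than $\Nm\gp^{e(M-1)}$ of them, so two have the same image. Take their difference for $y$, and put $u=y_1/x_1$.
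\end{proof}

\subsection{Intersection multiplicities}

Let $G$ be an open subset of affine $s$-space over $\Kb$, with coordinates $t_1,\dots,t_s$, and let $f_1,\dots,f_r$ be regular functions on $G$. Let $V$ be an irreducible component of codimension $r$ of their zero set. We write $\mult(V)$ for the length of $\Ocal_{G,V}/(f_1,\dots,f_r)$. A \emph{basis} of $V$ is a set $B\subset\{1,\dots,s\}$ such that $(t_l)_{l\in B}$ is a transcendence basis of $\Kb(V)$.

\begin{lem}\label{lemmult}
$(a)$ Let $T_1,\dots,T_s$ be positive integers and $o_1,\dots,o_r>0$. Assume that every derivative $\partial^\sigma f_j$ with $\sum_l\sigma_l/T_l<o_j$ vanishes on $V$. Then for every basis $B$ of $V$,
\[
\mult(V)\geq o_1\cdots o_r\prod_{l\notin B}T_l .
\]

$(b)$ Assume that the $f_j$ are polynomials of degree at most $g_l\geq1$ in each $t_l$. Then the sum of $\mult(V)$ over all $V$ admitting a given basis $B$ is at most $r!\prod_{l\notin B}g_l$.
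\end{lem}

\begin{proof}
View the $f_j$ as functions of the $r$ variables $(t_l)_{l\notin B}$ over an algebraic closure of $\Kb((t_l)_{l\in B})$. The generic point of a component $V$ with basis $B$ gives at least one isolated common zero $z$. Its multiplicity is $\mult(V)$, because the characteristic is zero. Distinct components give distinct zeros, so $(b)$ is B\'ezout's inequality for isolated zeros on $(\PP^1)^r$ (see \cite[\S12.2]{Fulton}).

For $(a)$, let $T$ be a common multiple of the $T_l$ and substitute $t_l-z_l=y_l^{T/T_l}$ for $l\notin B$. This multiplies the multiplicity by $\prod_{l\notin B}T/T_l$, and $f_j$ now vanishes at $y=0$ to order at least $To_j$. The multiplicity of an isolated zero is at least the product of the orders \cite[\S12.4]{Fulton}.
\end{proof}

\section{Proof of the main theorem}

\subsection{A zero estimate}\label{subzero}

Let $k,J\geq1$ and $\Lambda\geq4$ be integers, and let $b\in\Z^k$. Put
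\[
s=k+J,\qquad \theta=2/\Lambda,\qquad d_a=\Lambda^{J-a}\quad(1\leq a\leq J),
\]
and let $d_0\geq\Lambda^sd_1$ be an integer. On $G=\mathbb G_m^k\times\mathbb A^J$ we use two systems of coordinates. The first is $(X,Y)=(X_1,\dots,X_k,Y_1,\dots,Y_J)$, and the second is $(X,Z)$, where $Z_a=Y_aX^{-b}$. (In this subsection and the next, $X$ denotes these coordinates.)

Let $\partial^{\sigma,\beta}=\partial_X^\sigma\partial_Z^\beta/(\sigma!\beta!)$, computed in the coordinates $(X,Z)$. The \emph{weight} of $(\sigma,\beta)$ is
\[
\frac{|\sigma|}{\Lambda d_0}+\sum_{a=1}^J\frac{\beta_a}{d_a}.
\]
The \emph{index} of a function $F$ at a point is the least weight of a pair for which $\partial^{\sigma,\beta}F$ does not vanish there. The index is a valuation, and $\partial^{\sigma,\beta}$ lowers it by at most the weight of $(\sigma,\beta)$.

Put $F_{\sigma,\beta}=X^{\sigma-|\beta|b}\,\partial^{\sigma,\beta}F$. Since $X^\mu Y^\alpha=X^{\mu+|\alpha|b}Z^\alpha$, we have
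\begin{equation}\label{eqder}
(X^\mu Y^\alpha)_{\sigma,\beta}=\binom{\mu+|\alpha|b}{\sigma}\binom{\alpha}{\beta}X^\mu Y^{\alpha-\beta}.
\end{equation}
So $F\mapsto F_{\sigma,\beta}$ preserves the space $\mathcal P$ of polynomials in $(X,Y)$ of degree at most $d_0$ in each $X_j$ and at most $d_a$ in $Y_a$.

\begin{prop}\label{propzero}
Let $F\in\mathcal P$ be nonzero. The points of $G$ where $F$ has index greater than $s\theta$ lie in a union of at most $\Lambda^s$ hypersurfaces of the form $Z_a=\text{constant}$.
\end{prop}

\begin{proof}
For $0\leq j\leq s$, let $W_j$ be the set where $F$ has index greater than $j\theta$. It is the zero set of the $F_{\sigma,\beta}$ of weight at most $j\theta$. Choose $f_1,\dots,f_s\in\mathcal P$ successively as follows. The function $f_j$ is a linear combination of the $F_{\sigma,\beta}$ of weight at most $(j-1)\theta$. It does not vanish identically on any component of $\{f_1=\dots=f_{j-1}=0\}$ that is not contained in $W_{j-1}$.

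Let $z\in W_s$. Let $r$ be the least integer such that $W_r$ has a component $V$ through $z$ of codimension at most $r$, so that $1\leq r\leq s$. For $j\leq r$, every component of $W_{j-1}$ through $z$ has codimension at least $j$. By induction on $j\leq r$, every component of $\{f_1=\dots=f_j=0\}$ through $z$ therefore has codimension $j$. As $f_1,\dots,f_r$ vanish on $V$, it is a component of codimension $r$ of their zero set. Moreover, $f_j$ has index at least $(r-j+1)\theta$ along $V$. It suffices to show that at most $\Lambda^s$ varieties $V$ arise in this way, and that some $Z_a$ is constant on each.

We write a set of coordinates as $B=(B_0,B_1)$, with $B_0\subset\{1,\dots,k\}$ and $B_1\subset\{1,\dots,J\}$, and put
\[
\Pi(B)=d_0^{\,k-|B_0|}\prod_{a\notin B_1}d_a .
\]
We speak of $Y$-bases and $Z$-bases of $V$, according to the system of coordinates. Apply Lemma \ref{lemmult}$(a)$ in the coordinates $(X,Z)$, and Lemma \ref{lemmult}$(b)$ in the coordinates $(X,Y)$. For every $Z$-basis $B'$ and every $Y$-basis $B$ of $V$, we get
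\begin{equation}\label{eqmult}
r!\,\theta^r\Lambda^{k-|B'_0|}\,\Pi(B')\leq\mult(V)\leq r!\,\Pi(B).
\end{equation}
The upper bound even holds for the sum over all $V$ with $Y$-basis $B$.

\emph{Counting the varieties $V$.} From now on $X$ and $Z$ are restricted to $V$. Let $B_0$ index a transcendence basis of $\Kb(X)$, and let $(Z_a)_{a\in B_1}$ be a transcendence basis of $\Kb(V)$ over $\Kb(X)$. Then $B=(B_0,B_1)$ is both a $Y$-basis and a $Z$-basis, and it determines $r$. Taking $B'=B$, we see that at most $\theta^{-r}$ varieties $V$ lead to the same $B$. Their total number is thus at most $(1+\theta^{-1})^s\leq\Lambda^s$.

\emph{Separating $X$ from $Z$.} Suppose that some $Z_a$ is transcendental over the field generated by $(Z_{a'})_{a'\in B_1}$. Exchanging $a$ for a suitable element of $B_0$ gives a $Z$-basis $B'$ with $\Pi(B')/\Pi(B)=d_0/d_a\geq\Lambda^s$. This contradicts \eqref{eqmult}. Hence the transcendence degrees of $\Kb(X)$ and $\Kb(Z)$ add up to $\dim V$. It follows that $(B_0,B_1)$ is a basis of both kinds whenever $B_1$ indexes a transcendence basis of $\Kb(Z)$.

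\emph{Finding a constant coordinate.} Suppose that no $Z_a$ is constant on $V$. Let $\rk[a,a']$ be the transcendence degree of $\Kb(Z_a,\dots,Z_{a'})$. Select a transcendence basis $B_1$ of $\Kb(Z)$ greedily in the order $1,\dots,J$, and another one $B_1'$ greedily in the order $J,\dots,1$. For $1\leq t<J$, put
\[
x_t=|B_1\cap[1,t]|-|B_1'\cap[1,t]|=\rk[1,t]+\rk[t+1,J]-\rk[1,J]\geq0 .
\]
If $t+1\notin B_1$, then $\rk[1,t]=\rk[1,t+1]$, and submodularity of the transcendence degree gives $x_t\geq\rk[t+1,t+1]=1$. Since $1\in B_1$, we get
\[
\sum_{a\in B_1}(J-a)-\sum_{a\in B_1'}(J-a)=\sum_{t=1}^{J-1}x_t\geq J-|B_1| .
\]
For $B=(B_0,B_1)$ and $B'=(B_0,B_1')$, this says that $\Pi(B')/\Pi(B)\geq\Lambda^{J-|B_1|}$. As $r=(k-|B_0|)+(J-|B_1|)$, inequality \eqref{eqmult} gives $2^r=(\theta\Lambda)^r\leq1$, a contradiction.
\end{proof}

\subsection{Linear forms whose values have common exponents}

The next statement is the Diophantine core of the article.

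\begin{thm}\label{thmkey}
For every $M\geq2$ there is $\kappa=\kappa(K,M)\geq1$ with the following property. Let $k\geq1$ be an integer, let $A\geq2$ and $\eta\geq1$, and put $Q=(kA)^{\kappa k}$. Let $\ell_1,\dots,\ell_q$ be $q\geq Q$ linear forms on $K^M$ with $h^+(\ell_i)\leq\eta$, any $M$ of which are linearly independent. Let $x\in K^M$ satisfy
\[
\ell_i(x)=\xi_i^b=\xi_{i,1}^{b_1}\cdots\xi_{i,k}^{b_k}\qquad(1\leq i\leq q),
\]
where $b\in\Z^k$, $\xi_{i,j}\in K$ and
\[
|b_j|\leq A\,h(x),\qquad h(\xi_{i,j})\leq A,\qquad |\xi_{i,j}-1|_w<1 .
\]
Then $h(x)\leq Q\eta$.
\end{thm}

\begin{proof}
Put $H=h(x)$ and suppose that $H>Q\eta$. In this proof, constants depend only on $K$ and $M$.

\medskip
\emph{Step 1: parameters.} Put
\[
\eps=\frac1{12M},\qquad \Lambda=\frac4\eps,\qquad c_1=\Lambda(1+\log\Lambda+\varpi),\qquad J=\lceil c_2k\log(kA)\rceil .
\]
The constant $c_2$ is taken so large that, for all $k\geq1$ and $A\geq2$,
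\begin{equation}\label{eqJ}
J\geq\max(k,\log(kA),4/\eps),\qquad \bigl(1+c_1J^2kA/\varpi\bigr)^k\exp(-2\eps^2J)\leq\eps .
\end{equation}
Define $s,\theta,d_1,\dots,d_J$ as in subsection \ref{subzero}. Then $s\theta\leq\eps J$ and $d_1+\dots+d_J\leq2d_1$. Put
\[
e=\Bigl\lfloor\frac{H}{2\varpi d_1}\Bigr\rfloor,\qquad U_a=\varpi e\Lambda^{a-1},\qquad \Omega=U_J,\qquad d_0=\Bigl\lfloor\frac{\Omega}{c_1JkA}\Bigr\rfloor .
\]
Thus $d_aU_a=\Omega$ for $1\leq a\leq J$.

We have $\Lambda^J=(kA)^{O(k)}$ and $U_1\geq Q\eta/(2\Lambda^J)-\varpi$. Given a large constant $c_3\geq c_1$, we can therefore choose $\kappa$ so that
\[
Q>M\Lambda^{2J},\qquad U_1\geq c_3\,\eta\,JkA\,\Lambda^{2J}.
\]
Then $e\geq1$, $H/4\leq\Omega\leq H/2$ and $d_0\geq\Lambda^sd_1$. Also $d_1\eta\leq\Omega/c_3$. So, with $c_3$ large enough, each term $O(d_1\eta)$ below is at most $\Omega$.

Finally, every pair $(\sigma,\beta)$ of weight at most $s\theta$ satisfies
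\begin{equation}\label{eqrows}
|\sigma|\leq\eps J\Lambda d_0\leq\frac{\eps\Omega}{1+\log\Lambda+\varpi},\qquad \sum_a\beta_aU_a\leq\eps J\Omega .
\end{equation}

\medskip
\emph{Step 2: the approximations.} For $1\leq a\leq J$, Lemma \ref{lemDir} with exponent $e\Lambda^{a-1}$ gives a nonzero $x^{(a)}\in\Ocal_K^M$ and a number $u_a\in K$. Put
\[
y_{i,a}=\ell_i(x^{(a)}),\qquad z_{i,a}=y_{i,a}\,\xi_i^{-b}=u_a+\xi_i^{-b}\,\ell_i(x^{(a)}-u_ax).
\]
The coefficients of $\ell_i$ have $\nu\geq-\eta$, and $\nu(\ell_i(x))=0$. Hence $\min_j\nu(x_j)\leq\eta$, and
\begin{equation}\label{eqclose}
\nu(u_a)\geq-\eta,\qquad \nu(z_{i,a}-u_a)\geq U_a-\eta .
\end{equation}
The essential point is that $u_a$ does not depend on $i$.

Since $h(x^{(a)})\leq H/2+c_0<H$, the vector $x^{(a)}$ is not proportional to $x$. If $z_{i,a}$ took the same value $z$ for $M$ indices $i$, then $M$ independent forms would vanish at $x^{(a)}-zx$, which is impossible. So a hypersurface $Z_a=\text{constant}$ contains the point $(X,Y)=(\xi_i,y_i)$ for fewer than $M$ indices $i$.

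\medskip
\emph{Step 3: the determinant.} Consider the following matrix. Its columns are indexed by the
\[
R=(d_0+1)^k\prod_{a=1}^J(d_a+1)
\]
monomials $X^\mu Y^\alpha$ of $\mathcal P$. Its rows are indexed by the triples $(i,\sigma,\beta)$, with $1\leq i\leq q$ and $(\sigma,\beta)$ of weight at most $s\theta$. Its entries are the values of \eqref{eqder},
\begin{equation}\label{eqentry}
\binom{\mu+|\alpha|b}{\sigma}\binom\alpha\beta\,\xi_i^\mu\,y_i^{\alpha-\beta}.
\end{equation}
A relation between the columns would give a nonzero $F\in\mathcal P$ of index greater than $s\theta$ at every $(\xi_i,y_i)$. As $q>M\Lambda^s$, Proposition \ref{propzero} and Step 2 exclude this. So there is a nonzero $R\times R$ minor $\Delta\in K$.

\medskip
\emph{Step 4: the places $v\neq w$.} For integers $z$ and $j\geq0$, and for $E\geq2$, Cauchy's inequality for $(1+t)^z$ on $|t|=1/E$ gives $|\binom zj|\leq E^j\exp(2|z|/E)$. Take $E=9kAd_1$. Then $\log E\leq J(1+\log\Lambda)$, and
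\[
\sum_j\bigl|\mu_j+|\alpha|b_j\bigr|\leq kd_0+2d_1kAH\leq E\Omega .
\]
By \eqref{eqrows}, the first binomial coefficient in \eqref{eqentry} is therefore at most $\exp(\eps J\Omega+2\Omega)$ in absolute value. The second is at most $2^{2d_1}$.

At a finite place $v$, the logarithm of the absolute value of \eqref{eqentry} is at most
\[
d_0\sum_j\log^+|\xi_{i,j}|_v+2d_1\log^+\|\ell_i\|_v ,
\]
which depends only on the row. At an archimedean place we must add
\[
\Bigl(1-\frac1M\Bigr)\sum_a\alpha_aU_a+\eps J\Omega+2\Omega+O(d_1),
\]
which depends only on the column. The mean of $\sum_a\alpha_aU_a$ over the columns is $J\Omega/2$.

Now expand $\Delta$ and sum over $v\neq w$. We have $\log R\leq kd_0+2d_1$ and $kd_0(A+1)\leq\Omega$, so the product formula gives
\begin{equation}\label{equp}
\frac{\nu(\Delta)}{R}\leq\Bigl(1-\frac1M\Bigr)\frac{J\Omega}2+\eps J\Omega+4\Omega\leq\Bigl(\frac12-\frac1{2M}+2\eps\Bigr)J\Omega .
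\end{equation}

\medskip
\emph{Step 5: the place $w$.} On the region $|X_j-1|_w<1$ we have the expansion
\[
X^{\mu+|\alpha|b}Z^\alpha=\sum_{\rho,\gamma}\phi_{\rho,\gamma}(\mu,\alpha)\,(X-1)^\rho(Z-u)^\gamma,\qquad
\phi_{\rho,\gamma}(\mu,\alpha)=\binom{\mu+|\alpha|b}{\rho}\binom\alpha\gamma u^{\alpha-\gamma},
\]
where $\rho\in\Z_{\geq0}^k$ and $0\leq\gamma_a\leq d_a$. We regard each $\phi_{\rho,\gamma}$ as a row vector. By \eqref{eqclose}, its entries have $\nu\geq-2d_1\eta$.

The row $(i,\sigma,\beta)$ of our matrix is the convergent sum $\sum_{\rho,\gamma}g_{\rho,\gamma}\phi_{\rho,\gamma}$, where
\[
g_{\rho,\gamma}=\xi_i^{\sigma-|\beta|b}\binom\rho\sigma\binom\gamma\beta(\xi_i-1)^{\rho-\sigma}(z_i-u)^{\gamma-\beta}
\]
if $\rho\geq\sigma$ and $\gamma\geq\beta$, and $g_{\rho,\gamma}=0$ otherwise. Put
\[
\psi(\rho,\gamma)=\varpi|\rho|+\Omega\sum_a\gamma_a/d_a\geq0 .
\]
By \eqref{eqrows} and \eqref{eqclose},
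\[
\nu(g_{\rho,\gamma})\geq\psi(\rho,\gamma)-\eps J\Omega-\Omega-2d_1\eta .
\]
Expand $\Delta$ by multilinearity in the rows. Only terms with $R$ distinct pairs $(\rho,\gamma)$ survive. Hence
\[
\nu(\Delta)\geq\min\sum\psi(\rho,\gamma)-R(\eps J\Omega+2\Omega),
\]
where the sum runs over a set of $R$ distinct pairs and the minimum over all such sets.

Let us count the pairs with $\psi(\rho,\gamma)<(1/2-\eps)J\Omega$. There are at most $(1+J\Omega/\varpi)^k$ choices for $\rho$. If $\gamma$ is chosen uniformly at random, the $\gamma_a/d_a$ are independent, lie in $[0,1]$ and have mean $1/2$. By Hoeffding's inequality \cite{Hoeffding}, their sum is less than $(1/2-\eps)J$ with probability at most $\exp(-2\eps^2J)$. Since $d_0+1\geq\Omega/(c_1JkA)$, inequality \eqref{eqJ} shows that there are at most $\eps R$ such pairs. Therefore
\begin{equation}\label{eqlow}
\frac{\nu(\Delta)}R\geq(1-\eps)\Bigl(\frac12-\eps\Bigr)J\Omega-\eps J\Omega-2\Omega\geq\Bigl(\frac12-3\eps\Bigr)J\Omega .
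\end{equation}
Together, \eqref{equp} and \eqref{eqlow} give $1/(2M)\leq5\eps=5/(12M)$, a contradiction.
\end{proof}

\subsection{Rational points}

We now prove the main inequality over $K$, with some room in the exponents. Only the point matters here, and not the variety on which it lies.

\begin{prop}\label{proprat}
There is $c=c(K,N,m)>0$ with the following property. Let $\ell_1,\dots,\ell_n$ be linear forms over $K$, none of which vanishes at $P\in\PP^N(K)$. Assume that \eqref{eqeta} holds for this point $P$ and some $\eta\geq1$. Assume that at most $n/(8m)$ finite places of $S$ have norm greater than $P^*\geq3$, and that \eqref{eqcond} holds. Then
\[
N_S(P)\geq n^{3/5}h(P)-n^{9/5}\eta .
\]
\end{prop}

\begin{proof}
The constants $C,C_0,C_1$ depend only on $K,N,m$, and $c$ is chosen last. Condition \eqref{eqcond} gives $2\tau\log P^*\leq n^c$, so $n$ is as large as we wish if $c$ is small. Suppose that the conclusion fails, and put $H=h(P)$. Then
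\begin{equation}\label{eqfail}
H>n^{6/5}\eta,\qquad N_S(P)<n^{3/5}H .
\end{equation}
Scale each $\ell_i$ to have a coefficient equal to $1$. Then $\|\ell_i\|_v\geq1$ for all $v$, and $h^+(\ell_i)\leq\eta$. Choose coordinates $x$ for $P$ as in Lemma \ref{lemunits}$(b)$. We have $h(\ell_i(x))\leq2H$.

\medskip
\emph{Step 1: most divisors have few places.} For each finite $v\in S$, let $I_v$ be a set of $m$ indices carrying the largest values of $\lambda_{i,v}(P)$. Applying \eqref{eqeta} to $I_v\cup\{i\}$ gives $n_v\lambda_{i,v}(P)\leq\eta$ for $i\notin I_v$. Put $S_i=\{v: i\in I_v\}$, so that $\sum_i|S_i|\leq m\tau n$. Call $i$ \emph{good} if
\begin{itemize}
\item $|S_i|\leq8m\tau$;
\item $w\notin S_i$;
\item all places of $S_i$ have norm at most $P^*$;
\item $\sum_{v\notin S}n_v\lambda_{i,v}(P)\leq8n^{-2/5}H$.
\end{itemize}
Each condition excludes at most $n/8$ indices, so at least $n/2$ indices are good. We have $\log|\ell_i(x)|_v=\log\|\ell_i\|_v+\log\|x\|_v-\lambda_{i,v}(P)$. For good $i$, this and \eqref{eqfail} give
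\begin{equation}\label{eqrest}
\sum_{v\nmid\infty,\ v\notin S_i}n_v\bigl|\log|\ell_i(x)|_v\bigr|\leq\eta+C+|S|\eta+8n^{-2/5}H\leq C\tau n^{-1/5}H .
\end{equation}

\medskip
\emph{Step 2: factorisation.} Let $h_K$ be the class number of $K$, and put $g=h_K(\Nm\gp-1)$. For a finite place $v\neq w$ with prime ideal $\gp_v$, choose a generator of $\gp_v^{h_K}$ by Lemma \ref{lemunits}$(a)$, and let $\pi_v$ be its $(\Nm\gp-1)$-th power. Then
\[
(\pi_v)=\gp_v^g,\qquad h(\pi_v)\leq C\log\Nm\gp_v,\qquad |\pi_v-1|_w<1 .
\]
Let $\mathcal E$ be generated by the $(\Nm\gp-1)$-th powers of a fixed system of $r_K$ fundamental units. Put $k=\lfloor8m\tau\rfloor+r_K$.

Let $i$ be good. For each $v\in S_i$, divide $\ell_i(x)$ by the power of $\pi_v$ whose exponent is $\ord_v(\ell_i(x))/g$, rounded towards zero. Apply Lemma \ref{lemunits}$(a)$ and \eqref{eqrest} to the quotient. We obtain
\[
\ell_i(x)=t_i\,\xi_i^{b^{(i)}},\qquad b^{(i)}\in\Z^k,\qquad h(t_i)\leq C\tau(\log P^*)\,n^{-1/5}H\leq H .
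\]
The entries of $\xi_i\in(K^*)^k$ are the $\pi_v$ for $v\in S_i$, the generators of $\mathcal E$, and further entries $1$ with exponent $0$.

The exponents of the $\pi_v$, and the height of the product of these powers, are $O(h(\ell_i(x)))=O(H)$. So the factor in $\mathcal E$ has height $O(H)$, and its exponents are $O(H)$ as well. Thus $|b_j^{(i)}|\leq C_1H$ for all $j$.

Put $A=C_0\log P^*$, where $C_0\geq\max(8,2C_1+1)$ is so large that $h(\xi_{i,j})\leq A$ always holds. Put $Q=(kA)^{\kappa k}$, where $\kappa$ is the largest of the constants $\kappa(K,M)$ for $2\leq M\leq N+1$. By \eqref{eqcond} we have $Q^k\leq n^{Cc}$. So we may assume that
\begin{equation}\label{eqQsmall}
Q^k\leq n^{1/(40(N+1)^2)} .
\end{equation}
In particular, $h(t_i)\leq H/Q^2$.

\medskip
\emph{Step 3: a common exponent.} Cover $[-C_1H,C_1H]^k$ by at most $(2C_1Q^3+1)^k\leq Q^{4k}$ cubes of side $H/Q^3$. By \eqref{eqQsmall}, one cube contains $b^{(i)}$ for all $i$ in a set $I_0$ of at least $\sqrt n$ good indices. Let $b$ be one of these vectors. For $i\in I_0$,
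\begin{equation}\label{eqcommon}
\ell_i(x)=t_i'\,\xi_i^b,\qquad h(t_i')\leq h(t_i)+kAH/Q^3\leq2H/Q^2 .
\end{equation}

\medskip
\emph{Step 4: linear general position.} Put $q=\max(\lceil Q\rceil,m+1,N+1)$. By \eqref{eqQsmall}, $q^{(N+1)^2}\leq|I_0|$. Let $M\geq1$ be least such that some $M$-dimensional space of forms contains $\ell_i$ for at least $q^{M^2}$ indices $i\in I_0$. Then $M\leq N+1$.

In that space we can select $q$ of these forms, one after another, so that any $M$ are independent. This is clear if $M=1$. If $M\geq2$, each new form must avoid at most $q^{M-1}$ subspaces of dimension less than $M$. Each of these contains $\ell_i$ for fewer than $q^{(M-1)^2}$ indices $i\in I_0$, so a choice always remains. Renumber the selected forms as $\ell_1,\dots,\ell_q$.

Put $x'=(\ell_1(x),\dots,\ell_M(x))$. By Cramer's rule, $\ell_i=\ell_i'(\ell_1,\dots,\ell_M)$ for $i\leq q$, where the $\ell_i'$ are linear forms on $K^M$ with $h^+(\ell_i')\leq C\eta$. Any $M$ of them are independent. At every place,
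\[
\log\|x\|_v\leq\min_{i\leq m+1}\lambda_{i,v}^+(P)+\log\max_{i\leq m+1}|\ell_i(x)|_v .
\]
Summing over $v$ gives $H\leq h(x')+C\eta$, so $h(x')\geq H/2$. In particular $M\geq2$, and $|b_j|\leq A\,h(x')$.

By \eqref{eqcommon}, Theorem \ref{thmkey} applies to $x'$ and the forms $\ell_i'/t_i'$. With \eqref{eqfail} and \eqref{eqQsmall}, it gives
\[
H/2\leq h(x')\leq Q\bigl(2H/Q^2+C\eta\bigr)\leq H/4+CQ\eta<H/2 ,
\]
a contradiction.
\end{proof}

\subsection{Points of bounded degree}

\begin{proof}[Proof of Theorem \ref{thmmain}]
Let $\delta'=[L:K]\leq\delta$, and let $x\in L^{N+1}$ be coordinates of $P$. Let $\tilde x$ be the vector of coefficients of the form $\Nm_{L/K}(x_0T_0+\dots+x_NT_N)$. It defines a $K$-point $\tilde P$ of a projective space whose dimension depends only on $N$ and $\delta'$.

Evaluating a form of degree $\delta'$ at the coefficient vector of $\ell_i$ is a linear form $\tilde\ell_i$ on this space. It satisfies
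\[
\|\tilde\ell_i\|_v=\|\ell_i\|_v^{\delta'},\qquad \tilde\ell_i(\tilde x)=\Nm_{L/K}(\ell_i(x))\neq0 .
\]
Apply Gauss's lemma at the finite places and Gelfond's inequality at the archimedean ones \cite[\S1.6]{BG}. For each place $v$ of $K$ we get
\[
n_v\lambda_{i,v}(\tilde P)=\delta'\sum_{v'|v}n_{v'}\lambda_{i,v'}(P)+O(1),
\]
with no error term if $v$ is finite. Hence $N_S(\tilde P)=\delta'N_S(P)$. In the same way, $h(\tilde P)=\delta'h(P)+O(1)$.

Let $I$ be a set of $m\delta'+1$ indices and $v$ a place of $K$. For each $v'|v$, mark $m$ indices of $I$ carrying the largest values of $\lambda_{i,v'}(P)$. Some $i\in I$ stays unmarked, and for every $v'|v$ it satisfies
\[
\lambda^+_{i,v'}(P)\leq\sum_{I'\subset I,\ |I'|=m+1}\ \min_{j\in I'}\lambda_{j,v'}^+(P).
\]
Summing over $v$ shows that $\tilde P$ and the $\tilde\ell_i$ satisfy \eqref{eqeta}, with $m\delta'$ in place of $m$ and $C\eta$ in place of $\eta$. Here $C=C(K,N,m,\delta)$.

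Take $c$ at most the constants of Proposition \ref{proprat} for all $\delta'\leq\delta$. That proposition gives
\[
\delta'N_S(P)\geq n^{3/5}\bigl(\delta'h(P)-O(1)\bigr)-Cn^{9/5}\eta .
\]
If $c$ is small enough, then $n$ is large and \eqref{eqmain} follows.
\end{proof}

\section{Applications to integral points and to values of polynomials}

\begin{proof}[Proof of Corollary \ref{corint}]
If $N_S(P)=0$, inequality \eqref{eqmain} reads $h(P)\leq n^{3/2}\eta$. So we only have to check \eqref{eqcond}.

In case $(a)$, take $c'=c/(2(A+1)^2)$ and $P^*=\exp(n^{c'})$. The left side of \eqref{eqcond} is at most $(A+1)^2\log(2A+2)+\frac c2\log n$, which suffices for large $n$.

In case $(b)$, take $c'=\frac12\sqrt{c/(A+1)}$ and $P^*=\exp((\log n)^A)$. For large $n$,
\[
\tau^2\leq4c'^2\frac{\log n}{\log\log n},\qquad \log(2\tau\log P^*)\leq(A+1)\log\log n ,
\]
and \eqref{eqcond} follows.
\end{proof}

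\begin{proof}[Proof of Theorem \ref{thmpoly}]
Take $K=\Q$, $X=\PP^d$, $\delta=1$ and $\ell_i=x_0+ix_1+\dots+i^dx_d$. These hyperplanes are in general position by Vandermonde's determinant, and \eqref{eqetaPN} gives $\eta=O_d(\log n)$. The coefficients of $f$ are coordinates $x$ of a point $P$ with $\ell_i(x)=f(i)$ and $h(P)>n^2$.

Let $c'$ be the constant of Corollary \ref{corint} for $A=2$, and put
\[
y=\tfrac13\,c'\,n(\log n)^{3/2}(\log\log n)^{-1/2}.
\]
Let $S$ consist of $\infty$ and the primes up to $y$. For large $n$ we have $|S|\leq1+2y/\log n$ and $y\leq\exp((\log n)^2)$, so condition $(b)$ holds.

If $f(1)\cdots f(n)$ had no prime factor greater than $y$, the point $P$ would be $S$-integral. We would then have $n^2<h(P)\leq n^{3/2}\eta$, which is false for large $n$. So $c''=c'/3$ is suitable.
\end{proof}

\end{document}
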